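\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\PGL}{PGL}

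\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Superlinear lower bounds]%
      {Superlinear lower bounds\\ in the theorems of Faltings and de Franchis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $C$ be the genus two curve $y^2 = x^6 + 1$. We show that for every large~$r$
  there is a number field of degree at most~$r$ over which the Jacobian of~$C$ has
  rank at most~$r$, while $C$ has $\gg r^3$ rational points. So the constant in the
  uniform Mordell-Lang theorem grows at least cubically with the rank, and Stoll's
  question whether it is linear in the genus and the rank has a negative answer.

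  We also show that for every large~$g$ there is a compact Riemann surface of
  genus~$g$ with $\gg g^{4/3}$ non-constant holomorphic maps to~$C$. Thus the linear
  bound of Hurwitz for automorphisms has no analogue in the theorem of de Franchis,
  even when the target is fixed.

  Both results come from a morphism of a Picard modular threefold onto~$C$, which we
  apply to the Hecke translates of a CM point and of a modular curve.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

A curve of genus $g \ge 2$ has finitely many points over any number field, by the
theorem of Faltings~\cite{Faltings}, and Mazur~\cite{Mazur1986} asked whether their
number is controlled by the genus and the Mordell-Weil rank alone. To make this
precise, let $N(g,r)$ be the supremum of the number of points that a complex curve of
genus~$g$, embedded in its Jacobian, has in a subgroup of rank~$r$. Let $R(d,g,r)$ be
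the supremum of the number of rational points on a curve of genus~$g$ over a number
field of degree~$d$ whose Jacobian has rank~$r$. Clearly $R(d,g,r) \le N(g,r)$.

Stoll~\cite{Stoll} bounded the number of rational points on hyperelliptic curves with
$r \le g-3$ in terms of $d$, $g$ and~$r$, and Katz, Rabinoff and
Zureick-Brown~\cite{KRZB} did the same for all curves with $r \le g-3$. The finiteness
of~$N(g,r)$ in general is due to Dimitrov, Gao and Habegger~\cite{DGH} and
K\"uhne~\cite{Kuehne}. The best upper bound we know of is the recent estimate
\[ N(g,r) \le 10^{13} g^8 \min\Bigl\{1 + \frac{5}{4\sqrt{g}},\, 1 + \frac{3 \log g}{g}\Bigr\}^r \]
of Yu, Yuan and Zhou~\cite{YYZ}. For fixed~$g$ it is exponential in~$r$.

This leaves the problem of finding the true order of growth. The evident examples are
linear: the Weierstrass points of a hyperelliptic curve, together with $r$ conjugate
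pairs, give $N(g,r) \ge 2g + 2 + 2r$. The dimension count behind the Zilber-Pink
conjecture also points to linear growth, apart from points that occur systematically in
families. On this basis, the following was asked at the end of Section~2
of~\cite{Stoll}.

\begin{question}[Stoll] \label{Q:Stoll}
  Is $R(d,g,r) \ll_d g + r$? More strongly, is $N(g,r) \ll g + r$?
\end{question}

Our first result shows that the stronger estimate fails by a wide margin, already for a
single curve. Throughout the paper, $C$ is the smooth projective curve of genus~$2$
given by
\[ C \colon y^2 = x^6 + 1 \,, \]
and $J$ is its Jacobian.

\begin{theorem}[see Theorem~\ref{T:tower}] \label{T:points}
  There is a constant $\kappa > 0$ such that for every sufficiently large integer~$r$
  there is a number field~$K$ with
  \[ [K:\Q] \le r \,, \qquad \rank J(K) \le r \qquad\text{and}\qquad \#C(K) \ge \kappa r^3 \,. \]
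  In particular, $N(2,r) \gg r^3$.
\end{theorem}

The theorem also bears on the uniformity conjecture of Caporaso, Harris and
Mazur~\cite{CHM}. In the form due to Pacelli~\cite{Pacelli}, this predicts a bound for
the number of rational points in terms of the genus and the degree of the field. In
genus~$2$, such a bound has to be at least cubic in the degree.

There is a parallel problem for maps between curves. By the theorem of de Franchis, a
compact Riemann surface~$X$ of genus~$g$ has finitely many non-constant holomorphic maps
to a given one of genus at least~$2$. For maps from~$X$ to itself, Hurwitz's bound
$84(g-1)$ applies. For other targets the published upper bounds are at least
exponential in~$g$; see~\cite{Kani,Tanabe}. On the other hand, as Chen and
Salter~\cite{ChenSalter} point out, the largest known examples come from automorphism
groups and are linear in~$g$. (Kani's examples in~\cite{Kani} with more than
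polynomially many maps have varying targets.) Our second result gives superlinear
growth for a fixed target.

\begin{theorem}[see Theorem~\ref{T:modular}] \label{T:maps}
  There is a constant $\kappa > 0$ such that for every sufficiently large integer~$g$
  there is a compact Riemann surface of genus~$g$ that has at least $\kappa g^{4/3}$
  non-constant holomorphic maps to~$C$. For infinitely many~$g$ one can take a
  classical modular curve.
\end{theorem}

We do not improve the upper bounds, so a large gap remains in both problems. Nor do we
decide the first part of Question~\ref{Q:Stoll}, in which the degree is fixed; we show
only that the implied constant there would have to grow quadratically in~$d$
(Corollary~\ref{C:degree}).

To explain the construction, recall that Heegner points provide about~$d$ points on a
modular curve over the layer of degree~$d$ of an anticyclotomic tower; compare
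Mazur~\cite{Mazur1984}. The rank over this layer is~$O(d)$, so this gives linear growth
again. On a Shimura variety uniformized by the complex $3$-ball, the same kind of tower
carries about~$d^3$ CM points over its layer of degree~$d$. If the Shimura variety maps
onto a curve, we can push these points down to the curve, and the bound for the rank
is unaffected. The proof has the following steps.

\begin{enumerate}[1.]\addtolength{\itemsep}{1mm}
  \item We construct a non-constant morphism $f \colon Y \to C$, where $Y$ is the
        quotient of the $3$-ball by a \emph{congruence} subgroup of a unitary group
        (Theorem~\ref{T:pencil}).
  \item We deduce from the Andr\'e-Oort theorem that $f$ is boundedly many-to-one on the
        special points outside a proper closed subvariety (Proposition~\ref{P:AO}).
  \item For suitable prime powers~$q$ we write down $\gg q^3$ Hecke translates of a
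        CM point and $\gg q^4$ Hecke translates of a modular curve in~$Y$. By Step~2
        and equidistribution, a positive proportion of them remain distinct after
        applying~$f$ (Proposition~\ref{P:many}).
  \item All the translates of the curve are parameterized by one modular curve of
        genus~$O(q^3)$ (Theorem~\ref{T:modular}). All the translates of the point are
        defined over one field of degree~$O(q)$, over which $J$ has rank~$O(q)$
        (Lemmas \ref{L:field} and~\ref{L:rank}).
\end{enumerate}

The morphism in Step~1 comes from forgetting two out of six weighted points on the
line. Such forgetful maps between the ball quotients of Deligne and Mostow~\cite{DM},
which include fibrations found by Livn\'e, were studied by Deraux~\cite{Deraux}; see
also Stover~\cite{Stover} for non-compact quotients. What has to be proved here is that
a curve of genus~$2$ is reached on a congruence cover. The use of Andr\'e-Oort in Step~2
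is modeled on Cornut's proof~\cite{Cornut} that Heegner points are non-trivial. For the
unit equation, the counterpart of Theorem~\ref{T:points} is the existence of fields
with many exceptional units coming from cyclotomic and elliptic units; see
Grant~\cite{Grant}.

Section~\ref{S:notation} fixes notation. Sections \ref{S:pencil}, \ref{S:special}
and~\ref{S:hecke} contain Steps 1, 2 and~3. The rest of the paper depends on
Section~\ref{S:pencil} only through the statement of Theorem~\ref{T:pencil}. We prove
Theorem~\ref{T:maps} in Section~\ref{S:maps} and Theorem~\ref{T:points} in
Section~\ref{S:points}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Notation} \label{S:notation}

We set $\zeta = e^{2\pi i/6}$, $\calO = \Z[\zeta]$ and $E = \Q(\zeta) \subset \C$.
Note that $\zeta - 1$ is a unit. The image of~$\zeta$ in $\calO/\sqrt{-3}\,\calO = \F_3$
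is~$-1$, and its image in $\calO/2\calO = \F_4$ has order~$3$.

Let $(V,h)$ be a Hermitian space over~$E$ of signature~$(n,1)$. We write $\UU(V)$
and~$\SU(V)$ for the groups of rational points of its unitary and special unitary
groups. The set~$\BB(V)$ of negative lines in $V_\C = V \otimes_E \C$ is a complex ball
of dimension~$n$. For an $\calO$-lattice $L \subset V$ and an integer $m \ge 3$ we set
\[ \Gamma_L(m) = \{\gamma \in \UU(V) : \gamma L = L,\ (\gamma - 1) L \subset mL\} \,. \]
This group is torsion-free, so it acts freely on~$\BB(V)$. It lies in~$\SU(V)$, since
$1$ is the only unit of~$\calO$ that is congruent to~$1$ modulo~$m$. If $L'$ is another
lattice, then $\Gamma_L(m)$ contains~$\Gamma_{L'}(m')$ for some~$m'$. The quotient
$\Gamma_L(m) \backslash \BB(V)$ is a connected Shimura variety; it is smooth and
quasi-projective. The negative lines that are defined over~$E$ give special points
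on it.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A pencil on a Picard modular threefold} \label{S:pencil}

The aim of this section is the following result.

\begin{theorem} \label{T:pencil}
  There are a Hermitian space~$V$ over~$E$ of signature~$(3,1)$, a lattice
  $H \subset V$, an integer $m_0 \ge 3$ and a non-constant morphism
  $\Gamma_H(m_0) \backslash \BB(V) \to C$.
\end{theorem}

We first recall what we need about hypergeometric period maps. Consider a divisor
$D = \sum_{i=1}^n k_i (z_i)$ of degree~$12$ on the affine line, with distinct
points~$z_i$ and $1 \le k_i \le 5$, such that at least one~$k_i$ equals~$1$. Put
$F_D(t) = \prod_i (t - z_i)^{k_i}$ and $U_D = \PP^1(\C) \setminus \{z_1, \ldots, z_n\}$.
The $\calO$-multiples of the branches of~$F_D^{1/6}$ form a local system of rank one
with trivial monodromy at infinity, which extends to a local system~$\calL_D$ on~$U_D$.
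We set
\[ H_D = H^1_c(U_D, \calL_D) \,. \]
Since $\zeta - 1$ is a unit, $\calL_D/\frl\calL_D$ is non-trivial for each maximal
ideal~$\frl$ of~$\calO$, so its compactly supported cohomology is concentrated in
degree~$1$. It follows that $H_D$ is free of rank~$n-2$ and that
$H_D/\frl H_D = H^1_c(U_D, \calL_D/\frl\calL_D)$.

The following facts are proved in~\cite[\S\S2--3]{DM}. The cup product, multiplied by
one of $\pm\sqrt{-3}$, is a Hermitian form of signature $(n-3,1)$ on~$H_D$. The
differential $F_D^{-1/6}\,dt$ defines a class~$\omega_D$ in
$H_D \otimes \C = H^1(U_D, \calL_D \otimes \C)$, which spans a negative line, the
\emph{period} of~$D$. When the points~$z_i$ move, the lattices~$H_D$ form a local
system and the period varies holomorphically. It stays constant when $D$ is moved by a
path of M\"obius transformations, and modulo such motions the period map is a local
isomorphism to the ball.

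Let $\Lambda$ be the lattice~$H_D$ for a fixed reduced divisor~$D$ of degree~$12$, and
let $\UU(\Lambda)$ be its full group of isometries. The next theorem is due to Deligne
and Mostow~\cite{DM,Mostow} and Thurston~\cite{Thurston}, with the projective monodromy
group in place of~$\UU(\Lambda)$. That this group is the whole projective unitary group
of~$\Lambda$ was shown by Allcock~\cite{Allcock}; see also the account
in~\cite{HeckmanLooijenga}.

\begin{theorem} \label{T:twelve}
  The period map for reduced divisors extends continuously to all effective divisors
  of degree~$12$ on~$\PP^1$ with multiplicities at most~$5$. It induces a bijection
  between the $\PGL_2(\C)$-orbits of such divisors and the points of
  $\UU(\Lambda) \backslash \BB(\Lambda \otimes E)$.
\end{theorem}

We will use the multiplicities $(3,3,2,2,1,1)$. So let $P$ be the space of triples
$(a,b,c)$ of monic quadratic polynomials in~$\C[t]$ such that $abc$ is squarefree. We
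identify such a triple with the divisor~$D$ for which $F_D = a^3 b^2 c$. We fix a base
point $D_0 \in P$ and set $H = H_{D_0}$ and $V = H \otimes E$. Let $\tilde{P}$ be the
universal cover of~$P$. We then have the monodromy representation and the period map
\[ \rho \colon \pi_1(P, D_0) \To \UU(H) \qquad\text{and}\qquad
   \Per \colon \tilde{P} \To \BB(V) \,; \]
the latter is a $\rho$-equivariant holomorphic submersion.

\begin{lemma} \label{L:torelli}
  There is a positive multiple~$m_0$ of~$6$ with the following property. If
  $z, z' \in \tilde{P}$ satisfy $\Per(z') \in \Gamma_H(m_0) \Per(z)$, then the divisors
  below $z$ and~$z'$ are in the same $\PGL_2(\C)$-orbit.
\end{lemma}

\begin{proof}
  We recall how the period maps for six and for twelve points fit together. Let
  $D \in P$. Choose disjoint small closed disks centered at the six points of~$D$, and
  let $D'$ be a reduced divisor that has $k_i$ points in the interior of the disk
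  around~$z_i$. On the complement~$U$ of the disks we have $\calL_D \cong \calL_{D'}$.
  Extension by zero maps $H^1_c(U, \calL_D)$ isomorphically to~$H_D$, and it also maps
  it to~$H_{D'}$. Both maps respect cup products, so we obtain an isometric embedding
  $j \colon H_D \to H_{D'}$.

  Now contract the points of~$D'$ towards the centers of the disks by a
  factor~$\varepsilon \to 0$. Then $\omega_{D'}$ tends to~$j(\omega_D)$. Indeed, this can
  be tested on arcs joining points of~$D'$, since such arcs span the locally finite
  homology. On an arc inside the $i$th cluster, the integral of~$\omega_{D'}$
  is~$O(\varepsilon^{1 - k_i/6})$, and $j(\omega_D)$ vanishes. On an arc from one cluster to
  another, the integral tends to that of~$\omega_D$ along the limiting arc.

  For $D = D_0$ we get an embedding $j \colon H \to \Lambda$. The disks and the
  divisor~$D'$ can be carried along any path in~$P$. Therefore, for every
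  $z \in \tilde{P}$, the extended period map of Theorem~\ref{T:twelve} sends the divisor
  below~$z$ to the class of~$j(\Per(z))$.

  Choose a positive multiple~$m_0$ of~$6$ such that
  $m_0 \Lambda \subset jH \oplus (jH)^\perp$. Let $\gamma \in \Gamma_H(m_0)$, and let it
  act on $\Lambda \otimes E$ through~$j$ on~$jH$ and trivially on~$(jH)^\perp$. Then
  $(\gamma - 1) m_0 \Lambda \subset m_0\, jH$, so $\gamma \Lambda \subset \Lambda$. The same holds
  for~$\gamma^{-1}$, so $\gamma \in \UU(\Lambda)$. The claim now follows from the
  injectivity in Theorem~\ref{T:twelve}.
\end{proof}

On~$\tilde{P}$ we can label the roots $a_1, a_2$ of~$a$ and $b_1, b_2$ of~$b$ and form
the cross ratio
\[ \lambda = \frac{(a_1 - b_1)(a_2 - b_2)}{(a_1 - a_2)(b_1 - b_2)} \,. \]
We write $\delta_a, \delta_b, \delta_c$ for the discriminants of $a$, $b$, $c$ and
$r_{ab}, r_{ac}, r_{bc}$ for their resultants. These are nowhere vanishing functions
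on~$P$, and
\begin{equation} \label{E:lambda}
  \lambda (\lambda - 1) = \frac{r_{ab}}{\delta_a \delta_b} \,.
\end{equation}
Choosing a sixth root on~$\tilde{P}$, we obtain a non-constant holomorphic map
\[ \Phi \colon \tilde{P} \To C \,, \qquad
   \Phi = (x, y) = \Bigl(\bigl(4\lambda(\lambda - 1)\bigr)^{1/6},\ 2\lambda - 1\Bigr) \,. \]
The main point is that $\Phi$ is determined by a level structure.

\begin{lemma} \label{L:level}
  Let $\beta \in \pi_1(P, D_0)$ be such that $\rho(\beta)$ acts on~$H/6H$ as
  multiplication by a unit of~$\calO$. Then $\Phi$ is invariant under~$\beta$.
\end{lemma}

\begin{proof}
  Let $w(\cdot)$ denote the winding number along~$\beta$ of a nowhere vanishing function
  on~$P$. By~\eqref{E:lambda}, we have to show that $\beta$ exchanges neither $a_1, a_2$
  nor $b_1, b_2$, so that $w(\delta_a)$ and~$w(\delta_b)$ are even, and that
  \begin{equation} \label{E:goal}
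    w(r_{ab}) \equiv w(\delta_a) + w(\delta_b) \pmod 6 \,.
  \end{equation}

  Let $\frl$ be one of $\sqrt{-3}\,\calO$ and~$2\calO$, and put
  $\bar{\calL} = \calL_D/\frl\calL_D$. Let $T$ be the set of those points of~$D$ at which
  $\bar{\calL}$ has trivial monodromy. Then $\bar{\calL}$ extends to $U_D \cup T$, and there
  is an exact sequence
  \begin{equation} \label{E:sequence}
    0 \To \bigoplus_{t \in T} \bar{\calL}_t \To H_D/\frl H_D
      \To H^1_c(U_D \cup T, \bar{\calL}) \To 0
  \end{equation}
  of local systems on~$P$. By assumption, $\beta$ acts by the same scalar on all three
  terms.

  \medskip
  \emph{Reduction modulo~$\sqrt{-3}$.} Here $\bar{\calL}$ is the sign local system of the
  double cover $s^2 = a(t) c(t)$, and $T = \{b_1, b_2\}$. Since $\beta$ acts as a scalar
  on the first term of~\eqref{E:sequence}, it does not exchange $b_1$ and~$b_2$, and it
  multiplies $\sqrt{a(b_1) c(b_1)}$ and~$\sqrt{a(b_2) c(b_2)}$ by the same sign. The
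  product of these two functions is a square root of~$r_{ab} r_{bc}$, so
  \begin{equation} \label{E:one}
    w(r_{ab}) + w(r_{bc}) \equiv 0 \pmod 2 \,.
  \end{equation}
  The last term of~\eqref{E:sequence} is the first cohomology, with coefficients
  in~$\F_3$, of the genus one curve $s^2 = a(t) c(t)$. The standard generators of the
  braid group of the four branch points act on it by conjugate transvections. They
  therefore have the same non-zero image in the abelianization~$\Z/3\Z$ of~$\SL_2(\F_3)$,
  whereas the scalars~$\pm 1$ have image zero. The exponent sum of a braid is the winding
  number of the discriminant, and $\disc(ac) = \delta_a \delta_c r_{ac}^2$. Hence
  \begin{equation} \label{E:two}
    w(\delta_a) + w(\delta_c) + 2 w(r_{ac}) \equiv 0 \pmod 3 \,.
  \end{equation}

  \medskip
  \emph{Reduction modulo~$2$.} Now $T = \{a_1, a_2\}$. Let $\pi \colon X \to \PP^1$ be the
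  cyclic triple cover
  \[ X \colon u^3 = c(t)/b(t) \,, \]
  which has genus~$2$. Then $\bar{\calL}$ is the summand of~$\pi_* \F_2$ on which the deck
  group acts non-trivially, and the deck group acts on it as the group~$\F_4^\times$ of
  scalars. The last term of~\eqref{E:sequence} is~$H^1(X, \F_2)$. So there is a deck
  transformation $\tau \colon u \mapsto \eta u$, with $\eta^3 = 1$, such that $\beta$ acts
  like~$\tau$ on the first and the last term of~\eqref{E:sequence}.

  From the first term we see that $\beta$ does not exchange $a_1$ and~$a_2$, and that
  continuation along~$\beta$ multiplies the values of~$u$ above $a_1$ and~$a_2$ by~$\eta$.
  The product of a value above~$a_1$ and a value above~$a_2$ is a cube root
  of~$r_{ac}/r_{ab}$, and it is multiplied by~$\eta^2$.

  A permutation of the six Weierstrass points of a curve of genus~$2$ is determined by
  its effect on the $2$-torsion of the Jacobian. So the last term shows that $\beta$
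  permutes the Weierstrass points of~$X$ in the same way as~$\tau$ does. The
  function~$u$ has degree~$2$ on~$X$, so these points are given by $u^3 = v_1$ and
  $u^3 = v_2$, where $v_1, v_2$ are the roots of the quadratic polynomial
  $v \mapsto \disc(c - vb)$. A short computation gives
  \[ v_1 v_2 = \frac{\delta_c}{\delta_b} \qquad\text{and}\qquad
     (v_1 - v_2)^2 = \frac{16\, r_{bc}}{\delta_b^2} \,. \]
  Since $\tau$ does not exchange $v_1$ and~$v_2$, we find that
  \begin{equation} \label{E:three}
    w(r_{bc}) \equiv 0 \pmod 2 \,.
  \end{equation}
  Moreover, the cube roots of $v_1$ and~$v_2$ are multiplied by~$\eta$, so a cube root
  of~$\delta_c/\delta_b$ is multiplied by~$\eta^2$. Comparing with the previous paragraph,
  we obtain
  \begin{equation} \label{E:four}
    w(\delta_c) - w(\delta_b) \equiv w(r_{ac}) - w(r_{ab}) \pmod 3 \,.
  \end{equation}

  \medskip
  We have seen that $w(\delta_a)$ and~$w(\delta_b)$ are even. By \eqref{E:one}
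  and~\eqref{E:three}, so is~$w(r_{ab})$. This is~\eqref{E:goal} modulo~$2$.
  By~\eqref{E:two}, $w(r_{ac}) - w(\delta_c) \equiv w(\delta_a) \pmod 3$, and inserting
  this into~\eqref{E:four} gives~\eqref{E:goal} modulo~$3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:pencil}]
  Take $m_0$ as in Lemma~\ref{L:torelli} and set $Y_0 = \Gamma_H(m_0) \backslash \BB(V)$.
  Call a point of~$\BB(V)$ \emph{general} if it is not fixed by any non-scalar element
  of the countable group~$\UU(V)$. We claim that $\Phi(z') = \Phi(z)$ whenever $\Per(z)$
  is general and $\Per(z') = \gamma \Per(z)$ with $\gamma \in \Gamma_H(m_0)$.

  By Lemma~\ref{L:torelli}, some M\"obius transformation takes the divisor below~$z$ to
  the divisor below~$z'$. The M\"obius transformations that keep six given points away
  from~$\infty$ form a connected set. So we can move~$z$, along a path on which both
  $\Per$ and~$\lambda$ are constant, to a point in the same fiber of $\tilde{P} \to P$
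  as~$z'$. This does not change~$\Phi(z)$, so we may assume that $z' = \beta z$ with
  $\beta \in \pi_1(P, D_0)$. Then $\gamma^{-1} \rho(\beta)$ fixes~$\Per(z)$ and is therefore
  a scalar. This scalar preserves~$H$, so it is a unit. Since $6$ divides~$m_0$,
  Lemma~\ref{L:level} applies to~$\beta$ and proves the claim.

  Let $P_1 \to P$ be the finite covering that corresponds to $\rho^{-1}(\Gamma_H(m_0))$.
  By Lemma~\ref{L:level}, $\Phi$ descends to a map $P_1 \to C$, which is algebraic by its
  definition. The period map descends to a submersion $P_1 \to Y_0$, which is algebraic
  by Borel's theorem~\cite{Borel}. By the claim, the first map is constant on the very
  general fibers of the second. So the closure of the image of~$P_1$ in $Y_0 \times C$ is
  the graph of a non-constant rational map from~$Y_0$ to~$C$. A rational map from a smooth
  variety to a smooth projective curve of positive genus is a morphism.
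\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Special points in the fibers} \label{S:special}

From now on $(V,h)$ is the space from Theorem~\ref{T:pencil}, and $\BB = \BB(V)$. The
form $h(v,v)$ is an indefinite quadratic form in eight variables over~$\Q$, so it is
isotropic and $V$ contains a hyperbolic plane. We can therefore choose an orthogonal
basis $e_1, \ldots, e_4$ such that $h(e_1,e_1) = -1$, $h(e_2,e_2) = 1$, and $h(e_3,e_3)$
and~$h(e_4,e_4)$ are positive integers. We set $L = \calO e_1 \oplus \dots \oplus \calO e_4$,
fix $m \ge 3$ such that $\Gamma_L(m) \subset \Gamma_H(m_0)$, and write
\[ \Gamma = \Gamma_L(m) \qquad\text{and}\qquad Y = \Gamma \backslash \BB \,. \]
Theorem~\ref{T:pencil} gives a non-constant morphism $f \colon Y \to C$.

The fibers of~$f$ are surfaces. Nevertheless, $f$ is close to being injective on special
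points.

\begin{proposition} \label{P:AO}
  There are a proper closed subvariety $Z \subset Y$ and an integer $\mu \ge 1$ with the
  following property. For every special point $y \in Y \setminus Z$, there are at
  most~$\mu$ special points $y' \in Y$ such that $f(y') = f(y)$.
\end{proposition}

\begin{proof}
  The Andr\'e-Oort theorem says that the Zariski closure of a set of special points is a
  finite union of special subvarieties. It was proved by Tsimerman~\cite{Tsimerman} for
  moduli spaces of abelian varieties, and hence it holds for Shimura varieties of Hodge
  type such as $Y \times Y$. We apply it to the set of pairs $(y,y')$ of special points with
  $f(y) = f(y')$. Let $T$ be one of the resulting special subvarieties; it is contained
  in $Y \times_C Y$. We claim that $\dim T = 3$ if $T$ dominates the first factor.

  Write $G$ for the algebraic group~$\PU(V)$ and $\frg \cong \mathfrak{su}(3,1)$ for the
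  Lie algebra of~$G(\R)$. Then $T$ is the image of an orbit
  $G_1(\R)^+ \cdot (\xi, \xi') \subset \BB \times \BB$, where $G_1 \subset G \times G$ is a
  reductive subgroup whose Lie algebra~$\frh$ is stable under the Cartan involution
  at~$(\xi, \xi')$. The orbit is the symmetric space of~$G_1$. If $T$ dominates the first
  factor, then the first projection of~$\frh$ contains the $(-1)$-eigenspace of the Cartan
  involution at~$\xi$. This eigenspace generates~$\frg$, so the projection is onto.
  As $\frh$ is reductive, it is a direct sum $\frh_1 \oplus \frh_2$ of ideals, where
  $\frh_2$ is the kernel of the first projection and $\frh_1 \cong \frg$.

  Since $\frg$ is simple, the second projection of~$\frh_1$ is either~$0$ or~$\frg$. In the
  first case $T$ contains $Y \times \{y'\}$ for some~$y'$, which is impossible because $f$
  is not constant. In the second case the second projection of~$\frh_2$ is central
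  in~$\frg$, so $\frh_2 = 0$. Then $\frh \cong \frg$ and $\dim T = 3$, as claimed.

  So each of the finitely many~$T$ either does not dominate the first factor or is
  generically finite over it. Outside a suitable proper closed subvariety~$Z$ of~$Y$, the
  fibers of their union are then finite and of bounded size.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Hecke translates of a point and of a curve} \label{S:hecke}

We fix a prime $p \equiv 1 \pmod 3$ that does not divide $m\, h(e_3,e_3)\, h(e_4,e_4)$,
and write $p\calO = \frp \bar{\frp}$. Then $V \otimes \Q_p = V_\frp \oplus V_{\bar{\frp}}$.
The form~$h$ puts the two summands in duality, and $L_{\bar{\frp}}$ is the lattice dual
to~$L_\frp$. Using the basis $e_1, \ldots, e_4$, we identify $L_\frp$ with~$\Z_p^4$ and the
$\Q_p$-points of the special unitary group with $\SL(V_\frp) = \SL_4(\Q_p)$.

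Let $\Gamma[1/p]$ be the group of all $\gamma \in \SU(V)$ that preserve $L[1/p]$ and are
congruent to~$1$ modulo~$m$ on it. The stabilizer of~$L_\frp$ in this group is~$\Gamma$.
The special unitary group is simply connected and is not compact over~$\R$. By strong
approximation~\cite[Theorem~7.12]{PR}, $\Gamma[1/p]$ is therefore dense
in~$\SL_4(\Q_p)$, and $\Gamma$ is dense in~$\SL_4(\Z_p)$. It follows that
\[ \Gamma\gamma \longmapsto \gamma^{-1} L_\frp \]
is a bijection from $\Gamma \backslash \Gamma[1/p]$ to the set of lattices in~$V_\frp$ of
the same volume as~$L_\frp$. Under this bijection, a double coset corresponds to the set
of lattices with given elementary divisors relative to~$L_\frp$.

Let $s \in \{1,2\}$. We write $V = V' \oplus V''$, where $V'$ is spanned by
$e_1, \ldots, e_s$ and $V''$ by the remaining basis vectors, and we set
$\BB' = \BB(V') \subset \BB$. For $s = 1$ this is the single point $\xi_0 = \C e_1$, and
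for $s = 2$ it is a disk containing~$\xi_0$.

Let $q = p^{4n}$ with $n \ge 1$, and let $\calM_s(q)$ be the set of $(4-s) \times s$
matrices over~$\Z/q\Z$ whose reduction modulo~$p$ has rank~$s$. Since $p \ge 7$, we have
\begin{equation} \label{E:count}
  \#\calM_s(q) \ge \tfrac{1}{2}\, q^{s(4-s)} \,.
\end{equation}
For $M \in \calM_s(q)$ we define a lattice in $V_\frp = \Q_p^s \oplus \Q_p^{4-s}$ by
\[ L_{M,\frp} = q^{s/4} \bigl\{(v', v'') : v' \in q^{-1} \Z_p^s,\ v'' - Mv' \in \Z_p^{4-s}\bigr\} \,. \]
It does not depend on the choice of a lift of~$M$ to~$\Z_p$, it determines~$M$, and it has
the same volume as~$L_\frp$. We choose $\gamma_M \in \Gamma[1/p]$ with
$\gamma_M^{-1} L_\frp = L_{M,\frp}$ and set $L_M = \gamma_M^{-1} L$. The component of~$L_M$
at~$\bar{\frp}$ is dual to~$L_{M,\frp}$, and away from~$p$ it agrees with~$L$. Finally, we
define
\[ \varphi_M \colon \BB' \To Y \,, \qquad \xi \longmapsto \Gamma \gamma_M \xi \,. \]

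\begin{lemma} \label{L:distinct}
  The maps $\varphi_M$, for $M \in \calM_s(q)$, are pairwise distinct.
\end{lemma}

\begin{proof}
  Assume that $\varphi_M = \varphi_{M'}$. For each $\xi \in \BB'$ there is then some
  $\gamma \in \Gamma$ such that $\alpha = \gamma_{M'}^{-1} \gamma \gamma_M$ fixes~$\xi$. When
  $s = 2$, one and the same~$\gamma$ works for infinitely many~$\xi$, since $\Gamma$ is
  countable. In both cases we obtain an element $\alpha \in \Gamma[1/p]$ that fixes a
  point of~$\BB$, preserves $V'$ and hence~$V''$, and satisfies $\alpha L_M = L_{M'}$.

  Because $M$ has rank~$s$ modulo~$p$, we have
  \[ L_{M,\frp} \cap V'_\frp = q^{s/4} \Z_p^s \qquad\text{and}\qquad
     L_{M,\frp} \cap V''_\frp = q^{s/4} \Z_p^{4-s} \,, \]
  and the same holds for~$M'$. So $\alpha$ preserves both of these lattices, and with them
  their sum~$q^{s/4} L_\frp$. This shows that $\alpha \in \Gamma$. Since $\Gamma$ acts freely
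  on~$\BB$, we conclude that $\alpha = 1$ and $M = M'$.
\end{proof}

\begin{lemma} \label{L:avoid}
  Let $Z$ be as in Proposition~\ref{P:AO}. If $n$ is sufficiently large, then
  $\varphi_M(\xi_0) \notin Z$ for at least half of all $M \in \calM_s(q)$.
\end{lemma}

\begin{proof}
  We use the equidistribution theorem of Clozel, Oh and Ullmo~\cite{COU}; see
  also~\cite{EskinOh}. It applies to congruence subgroups of simply connected, almost
  simple groups over~$\Q$ that are not compact over~$\R$, and in our situation it says
  the following. Let $\Gamma \alpha_n \Gamma$ be double cosets in~$\SU(V)$ whose degrees
  $\#(\Gamma \backslash \Gamma \alpha_n \Gamma)$ tend to infinity, and let $\xi$ be any point
  of~$\BB$. Then the points $\Gamma \gamma \xi$, for $\Gamma\gamma \subset \Gamma \alpha_n \Gamma$,
  become equidistributed for the invariant probability measure on~$Y$. Since $Z$ is
  closed and has measure zero, the proportion of them that lie in~$Z$ tends to zero.

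  For fixed~$n$, the lattices~$L_{M,\frp}$ all have the same elementary divisors. So the
  cosets~$\Gamma \gamma_M$, which are distinct, lie in one double coset. Its degree is the
  number of free direct summands of rank~$s$ in~$(\Z/q\Z)^4$. Each of these is a graph
  over one of at most six coordinate subspaces, so the degree is at most~$6 q^{s(4-s)}$.
  By~\eqref{E:count}, the~$\Gamma \gamma_M$ make up at least one twelfth of the double
  coset, and the claim follows.
\end{proof}

\begin{proposition} \label{P:many}
  If $n$ is sufficiently large, then there are at least $q^{s(4-s)}/(4\mu)$ distinct maps
  among the $f \circ \varphi_M \colon \BB' \to C$ with $M \in \calM_s(q)$. For $s = 2$, this
  remains true if we count only non-constant maps.
\end{proposition}

\begin{proof}
  Call $M$ \emph{good} if $\varphi_M(\xi_0) \notin Z$. By Lemma~\ref{L:avoid}
  and~\eqref{E:count}, there are at least $q^{s(4-s)}/4$ good matrices.

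  There is a line $\xi \in \BB'$, defined over~$E$, such that the points~$\varphi_M(\xi)$
  for good~$M$ are pairwise distinct and lie outside~$Z$. For $s = 1$ we take~$\xi_0$ and
  use Lemma~\ref{L:distinct}. For $s = 2$, the same lemma shows that the points to be
  avoided form a finite union of proper closed analytic subsets of the disk~$\BB'$,
  whereas the lines defined over~$E$ are dense in it. The points~$\varphi_M(\xi)$ are
  special, so by Proposition~\ref{P:AO} at most~$\mu$ of them have the same image
  under~$f$. This gives the required number of distinct maps, all coming from good~$M$.

  If $s = 2$ and $M$ is good, then $\varphi_M(\BB')$ contains infinitely many special
  points, among them $\varphi_M(\xi_0) \notin Z$. By Proposition~\ref{P:AO} they cannot all
  lie in one fiber of~$f$, so $f \circ \varphi_M$ is not constant.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

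\section{A lower bound for the number of maps} \label{S:maps}

In this section $s = 2$. We write $X(N)$ for the compact modular curve attached to the
principal congruence subgroup of level~$N$ in~$\SL_2(\Z)$. Its genus is less than~$N^3$.

\begin{theorem} \label{T:modular}
  There is an integer $m_1 \ge 1$ such that for $q = p^{4n}$ with $n$ sufficiently large,
  there are at least $q^4/(4\mu)$ non-constant morphisms $X(m_1 q) \to C$.
\end{theorem}

\begin{proof}
  The vectors $v_1 = e_1 + e_2$ and $v_2 = \pm\sqrt{-3}\,(e_1 - e_2)$ are isotropic, and
  $h(v_1, v_2)$ is purely imaginary. So $\SL_2(\Q)$, acting on~$V'$ by matrices with
  respect to this basis and trivially on~$V''$, is a subgroup of~$\SU(V)$. For the right
  choice of sign, $\tau \mapsto \C(\tau v_1 + v_2)$ identifies the upper half plane
  with~$\BB'$, and the action becomes the usual one.

  Let $L' = \calO e_1 \oplus \calO e_2$. We have $6L' \subset \calO v_1 \oplus \calO v_2 \subset L'$.
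  Set $m_1 = 6m$, and let $\alpha \in \SL_2(\Z)$ be congruent to~$1$ modulo~$m_1 q$. Then
  $(\alpha^{\pm 1} - 1) L' \subset mq L'$. In particular, $\alpha \in \Gamma$. Moreover, on~$V_\frp$
  we have $\alpha(v', v'') = (\alpha v', v'')$, and $\alpha v' - v' \in \Z_p^2$ whenever
  $v' \in q^{-1} \Z_p^2$. So $\alpha$ preserves~$L_{M,\frp}$, which means that
  $\gamma_M \alpha \gamma_M^{-1} \in \Gamma$, for every $M \in \calM_2(q)$.

  It follows that all the maps $f \circ \varphi_M$ descend to the open modular curve of
  level~$m_1 q$. They extend over the cusps by the big Picard theorem, because $C$ is
  compact and hyperbolic. Now apply Proposition~\ref{P:many}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:maps}]
  The curve $X(m_1 q)$ has genus less than $(m_1 q)^3$, which gives the statement on
  modular curves. Given a large~$g$, take the largest $q = p^{4n}$ such that
  $2 (m_1 q)^3 \le g$. Then $q \gg g^{1/3}$. A curve of genus~$g_0$ has ramified double
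  covers of every genus $\ge 2 g_0$. So there is a curve of genus~$g$ that
  covers~$X(m_1 q)$, and it has at least $q^4/(4\mu) \gg g^{4/3}$ non-constant maps to~$C$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A lower bound for the number of rational points} \label{S:points}

Now let $s = 1$, and write $y_M = \varphi_M(\xi_0)$ for $M \in \calM_1(q)$. To find a field
of definition for these points we use the standard description of~$Y$ as a moduli space;
see~\cite[\S\S5 and~8]{Kottwitz}.

A point $\xi \in \BB$ defines a new complex structure on $V \otimes_\Q \R = V_\C$, given
by~$i$ on~$\xi^\perp$ and by~$-i$ on~$\xi$. With this complex structure,
$A_\xi = (V \otimes_\Q \R)/L$ is an abelian fourfold. It comes with an action of~$\calO$,
a polarization whose Riemann form is a fixed multiple of the imaginary part of~$h$, and
the level structure $m^{-1}L/L = A_\xi[m]$. Two points of~$\BB$ give isomorphic objects
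exactly when they are $\Gamma$-equivalent, and in this way $Y$ becomes a connected
component of the complex fiber of a fine moduli scheme over~$E$. So $Y$ has a model over a
number field $K_0 \supset E$ such that $\Aut(\C/K_0)$ acts on~$Y(\C)$ by conjugating the
abelian varieties together with their additional structure.

The abelian variety $A = A_{\xi_0}$ splits along the basis $e_1, \ldots, e_4$ as
\[ A = A_1 \times A_2 \times A_2 \times A_2 \,. \]
Here $A_1$ and~$A_2$ are the elliptic curve $y^2 = x^3 + 1$ with its two conjugate actions
of~$\calO$, and the polarization is a product polarization. So $A$, its $\calO$-action and
its polarization are defined over~$E$. The $p$-adic Tate module of~$A$ is
$L_\frp \oplus L_{\bar{\frp}}$, and the Galois group of~$E$ acts on $L_\frp = \Z_p^4$ by
\[ \diag(\chi_1, \chi_2, \chi_2, \chi_2) \,, \]
where $\chi_1$ and~$\chi_2$ are characters with values in~$\Z_p^\times$ that are unramified
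outside~$6p$.

We enlarge~$K_0$, once and for all, so that the following conditions hold.
\begin{enumerate}[\upshape(i)]
  \item The points of $A[mp]$ are defined over~$K_0$. In particular,
        $\chi_1 \equiv \chi_2 \equiv 1 \pmod p$ on the Galois group of~$K_0$.
  \item The morphism~$f$ is defined over~$K_0$.
\end{enumerate}
The second condition can be met because there are only finitely many non-constant
morphisms $Y \to C$, by the theorem of de Franchis, and $\Aut(\C/K_0)$ permutes them.

For $q = p^{4n}$, let $K_n$ be the extension of~$K_0$ cut out by the character
$\chi_2/\chi_1$ modulo~$q$. It is Galois and unramified outside~$6p$, and by~(i) its Galois
group is a $p$-group of order at most~$q$.

\begin{lemma} \label{L:field}
  We have $y_M \in Y(K_n)$ for all $M \in \calM_1(q)$.
\end{lemma}

\begin{proof}
  By means of~$\gamma_M^{-1}$, the object corresponding to~$y_M$ is identified with
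  $(V \otimes_\Q \R)/L_M$, equipped with the complex structure of~$\xi_0$, the given
  $\calO$-action and Riemann form, and the level structure that comes from
  $L_M[1/p] = L[1/p]$. Here we use that $\gamma_M$ is unitary and congruent to~$1$
  modulo~$m$.

  From $q^{1/4} L_\frp \subset L_{M,\frp} \subset q^{-3/4} L_\frp$ and duality we get
  $qL \subset L_M$. So multiplication by~$q$ identifies this abelian variety with~$A/G_M$,
  where $G_M = q^{-1} L_M/L$ is a finite $p$-group. The additional structure on~$A/G_M$
  is determined by that on~$A$: the quotient map is $\calO$-linear, it pulls the
  polarization back to $q^2$ times that of~$A$, and it takes the level structure of~$A$
  to $q$ times that of~$A/G_M$. Hence an element $\sigma \in \Aut(\C/K_0)$ fixes~$y_M$ as
  soon as it preserves~$G_M$, that is, as soon as it preserves the lattice
  $L_M \otimes \Z_p$ in the rational Tate module of~$A$.

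  The action of~$\sigma$ on the Tate module is $\calO$-linear and preserves the Weil
  pairing up to a unit. Since $L_{M,\bar{\frp}}$ is dual to~$L_{M,\frp}$, it is enough that
  $\sigma$ preserves~$L_{M,\frp}$. But $\sigma L_{M,\frp} = L_{M',\frp}$ with
  $M' = (\chi_2/\chi_1)(\sigma)\, M$, and $M' = M$ when $\sigma$ fixes~$K_n$.
\end{proof}

The bound for the rank is a standard descent argument.

\begin{lemma} \label{L:rank}
  There is a constant~$\nu$ such that $\rank J(K_n) \le \nu\, [K_n : K_0]$ for all~$n$.
\end{lemma}

\begin{proof}
  Let $\Pi$ be the Galois group of the maximal extension of~$K_0$ that is unramified
  outside~$6p$, and let $\Pi_n \subset \Pi$ be the open normal subgroup that corresponds
  to~$K_n$. The group $H^1(\Pi, J[p])$ is finite; let $\nu$ be its dimension over~$\F_p$.
  Since $J$ has good reduction outside~$6$, Kummer theory and Shapiro's lemma give
  \[ J(K_n)/pJ(K_n) \hookrightarrow H^1(\Pi_n, J[p])
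       \cong H^1\bigl(\Pi,\, J[p] \otimes \F_p[\Pi/\Pi_n]\bigr) \,. \]
  As $\Pi/\Pi_n$ is a $p$-group, $\F_p[\Pi/\Pi_n]$ has a filtration with $[K_n : K_0]$
  successive quotients, each of which is the trivial module~$\F_p$. By the long exact
  cohomology sequence, the group on the right has dimension at most $\nu\, [K_n : K_0]$.
\end{proof}

We can now put everything together.

\begin{theorem} \label{T:tower}
  For $q = p^{4n}$ with $n$ sufficiently large, we have
  \[ [K_n : \Q] \le [K_0 : \Q]\, q \,, \qquad \rank J(K_n) \le \nu q
     \qquad\text{and}\qquad \#C(K_n) \ge \frac{q^3}{4\mu} \,. \]
\end{theorem}

\begin{proof}
  The first two inequalities follow from $[K_n : K_0] \le q$ and Lemma~\ref{L:rank}. By
  Lemma~\ref{L:field} and condition~(ii), the points~$f(y_M)$ lie in~$C(K_n)$. By
  Proposition~\ref{P:many}, at least $q^3/(4\mu)$ of them are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:points}]
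  Given a large~$r$, take the largest $q = p^{4n}$ such that
  $\max\{\nu, [K_0:\Q]\}\, q \le r$, and set $K = K_n$. Then $q \gg r$, and
  Theorem~\ref{T:tower} gives the first statement. For the second, embed~$C$ in~$J$ using
  the rational point~$(0,1)$, and enlarge~$J(K)$ to a subgroup of~$J(\C)$ of rank
  exactly~$r$.
\end{proof}

\begin{corollary} \label{C:degree}
  Suppose that $R(d,2,r) \le \theta(d)\,(2 + r)$ for all $d$ and~$r$. Then
  $\limsup_{d \to \infty} \theta(d)/d^2 > 0$.
\end{corollary}

\begin{proof}
  For $d = [K_n : \Q]$, Theorem~\ref{T:tower} gives $\theta(d) \gg q^2 \gg d^2$. The
  fields~$K_n$ are nested and $\#C(K_n)$ is unbounded, so by Faltings' theorem these
  degrees tend to infinity.
\end{proof}

\begin{remark}
  The exponents $3$ and~$4/3$ reflect the dimension of~$Y$. For a ball of dimension~$k$,
  the matrices~$M$ of Section~\ref{S:hecke} would have $k$ entries when $s = 1$ and
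  $2(k-1)$ entries when $s = 2$, while the degree of the field would still be~$O(q)$ and the
  genus of the modular curve~$O(q^3)$. So three is the smallest dimension in which this
  construction can give more than linearly many maps. We do not know a congruence
  quotient of a ball of dimension at least four that maps onto a curve of genus at least
  two.
\end{remark}

In view of these results, it seems natural to replace the second part of
Question~\ref{Q:Stoll} by the following.

\begin{question}
  Is $N(g,r)$ bounded by a polynomial in~$r$ when $g$ is fixed? If so, can the degree of
  the polynomial be taken to be independent of~$g$?
\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
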